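\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\mo}{\operatorname{Mor}}
\newcommand{\spec}{\operatorname{Spec}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ran}{\operatorname{ran}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\dv}{\operatorname{div}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Spectral gaps at all frequencies]{The Morse Index and Spectral Gaps at All Frequencies for Multidimensional Periodic Operators}
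\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Periodic operators, Bethe--Sommerfeld conjecture, Morse index, spectral gaps, photonic crystals, eigenvalue clusters}

\begin{abstract}
We show that the Bethe--Sommerfeld property fails, in every dimension and at all frequencies, for periodic operators with piecewise analytic coefficients. Given $n\ge2$, a lattice in $\R^n$ and $\eps>0$, we construct a uniformly elliptic periodic operator $-\dv\sigma\nabla$, with finitely many analytic pieces per cell, whose spectrum lies within $O(\eps(\ell+1))$ of the eigenvalues $\ell(\ell+n-1)$ of the round sphere. The gaps have length of order $\sqrt\lambda$, which is the largest possible, and the spectrum has upper density at most $2\eps$. In each gap the Morse index is given by an explicit formula that does not involve the quasi-momentum. The proof rests on a perturbation theorem, uniform in the frequency, for vector valued Laplacians on a spherical simplex.
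\end{abstract}

\maketitle

\section{Introduction}

The Bethe--Sommerfeld theorem may be read as a statement about the Morse index. Let $V$ be a smooth real periodic potential on $\R^n$, $n\ge2$, and let $-\Delta_\theta$ be the Laplacian on the unit cell with $\theta$-periodic boundary conditions. Then, for all sufficiently large $\lambda$,
\begin{equation}\label{BS}
\min_\theta\mo(-\Delta_\theta+V-\lambda)<\max_\theta\mo(-\Delta_\theta+V-\lambda).
\end{equation}
In particular, the spectrum of $-\Delta+V$ in $L^2(\R^n)$ has finitely many gaps. In this generality the theorem is due to Parnovski \cite{P08}. It was extended to smooth perturbations of any lower order in \cite{PS10}, and we refer to \cite[Section 6.1.3]{K16} for its history. Latushkin, Sukhtayev and Sukhtaiev \cite{LSS} expressed the Morse index of $\theta$-periodic Schr\"odinger operators through the Maslov index, that is, as a signed count of conjugate points. Their formulas hold for each $\theta$ separately and do not say whether the count has to depend on $\theta$.

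This question is much less understood for the operators of acoustics and optics,
\begin{equation}\label{H}
H=-\rho^{-1}\dv\sigma\nabla,
\end{equation}
whose principal part is periodic. Finiteness of the number of gaps was conjectured for photonic crystals by Kuchment \cite[Conjecture 7.8]{K01} and for periodic manifolds by Post \cite{Po03}. It was proved for separable planar media by Vorobets \cite{V11}. Gaps can be opened by high contrast or by thin junctions, and any finite number of them can be obtained in this way \cite{FK96,G97,HL00,Po03}. These constructions are not uniform in the number of the eigenvalue, as is stressed in \cite{Po03,LP08}, so they give no information at high frequencies. Recently Ammari, Gao and Qiu \cite{AGQ} constructed planar operators $-\dv\sigma\nabla$ with infinitely many gaps, and announced an analogue for the three-dimensional Maxwell operator. Their coefficients are bounded and measurable. Each new gap comes from a new layer with a finer microstructure, so the medium has infinitely many scales, and the gaps are produced along a sparse sequence of frequencies.

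Our aim is to show that finitely many analytic pieces suffice, in every dimension, and that almost the entire frequency axis can then be forbidden. Let $\kappa=(n-1)/2$. For $0<\eps<1/2$ and $\ell=0,1,2,\dots$ put
\begin{align}
G_\ell(\eps)&=\big\{\lambda>0\,\big|\ \ell+\eps<\sqrt{\lambda+\kappa^2}-\kappa<\ell+1-\eps\big\},\label{G}\\
N_\ell&=2^{n-1}n!\left[\binom{\lfloor \ell/2\rfloor+n}{n}+\binom{\lfloor(\ell+n-1)/2\rfloor}{n}\right].\label{N}
\end{align}
The interval $G_\ell(\eps)$ has length $(1-2\eps)(2\ell+n)$. It lies between the consecutive eigenvalues $\ell(\ell+n-1)$ and $(\ell+1)(\ell+n)$ of the Laplacian on the sphere $S^n$. The main result, see Theorems \ref{twophase} and \ref{divform}, is as follows.
{\em For every $n\ge2$, every lattice in $\R^n$ and every $\eps\in(0,1/2)$ there is a periodic, uniformly elliptic, piecewise analytic, real symmetric matrix function $\sigma$ such that the operator $H=-\dv\sigma\nabla$ satisfies
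\begin{equation}\label{main}
\spec(H)\cap G_\ell(\eps)=\emptyset,\qquad \mo(H_\theta-\lambda)=N_\ell
\end{equation}
for all $\ell\ge0$, all $\lambda\in G_\ell(\eps)$ and all quasi-momenta $\theta$.}

Thus the analogue of \eqref{BS} fails on a set of energies of density at least $1-2\eps$. As far as we know, this is the first example of an operator \eqref{H} on $\R^n$, $n\ge2$, with piecewise smooth coefficients and infinitely many gaps. The gaps survive the addition of any bounded matrix valued potential, apart from finitely many of them (Corollary \ref{pot}). For $n=2$ we also obtain a photonic crystal with these gaps in both polarizations (Corollary \ref{max}). The order $\sqrt\lambda$ of the gaps is the largest possible for piecewise smooth coefficients, and it cannot occur for smooth ones (Theorem \ref{smooth}). Our media are anisotropic and discontinuous. We do not address the conjecture of \cite{AGQ} on continuous coefficients, nor the three-dimensional Maxwell operator.

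The medium is easy to describe. We cut the cell into simplices, map each of them onto the positive orthant of $S^n$, and pull back the round metric. We then color the simplices as a checkerboard and multiply both $\sigma$ and $\rho$ by $\tau^2$ on the black ones. In the limit $\tau\to0$ the simplices decouple into Neumann and Dirichlet problems, whose eigenvalues are eigenvalues of $S^n$. Each ingredient has a history. The folding of a triangulation onto a sphere goes back to Alexander \cite{A20}, decoupling by high contrast is used in \cite{FK96,HL00}, and the clustering of eigenvalues caused by periodic geodesics is the subject of \cite{W77,CdV79}.

The new point is that a fixed small $\tau$ moves the square roots of \emph{all} eigenvalues by $O(\tau)$ only. Dirichlet--Neumann bracketing cannot show this, since the two counting functions differ by a quantity of order $\lambda^{(n-1)/2}$. Nor is the perturbation regular. The interface conditions on adjacent faces do not commute, waves are diffracted at faces of every codimension, and eigenfunctions have edge singularities $r^\nu$ with $\nu=O(\tau)$. We compare instead the wave propagators, in operator norm, by induction on the dimension. Near each face the simplex is a suspension of a simplex of lower dimension, and we separate variables there, as Cheeger and Taylor \cite{CT82} do on cones. The induction closes because the Gegenbauer basis is a Lipschitz function of its order in operator norm.

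\smallskip
{\bf Notations.} We write $\N_0=\{0,1,2,\dots\}$, and $\cB(\cH)$ for the bounded operators on a Hilbert space $\cH$. The Morse index $\mo(T)$ is the number of negative eigenvalues of $T$, counted with multiplicities. The lattice is generated by $a_1,\dots,a_n$, and $Q$ is the closed parallelepiped spanned by these vectors. In \eqref{H}, the function $\rho$ and the real symmetric matrix $\sigma$ are periodic, positive, and bounded together with their inverses. The operator $H$ acts in $L^2(\R^n,\rho\,dx)$ and is defined by the form $\int(\sigma\nabla u,\nabla u)\,dx$. For $\theta\in[0,1)^n$, the operator $H_\theta$ is defined by the same integral over $Q$, on the functions $u\in H^1_{\rm loc}(\R^n)$ with $u(x+a_j)=e^{2\pi i\theta_j}u(x)$. By Floquet theory, $\spec(H)=\bigcup_\theta\spec(H_\theta)$, see \cite{K16}. A periodic function is \emph{piecewise analytic} if the torus is a finite union of analytic images of compact convex polyhedra, on each of which the function is analytic up to the boundary.

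\section{Abstract results}\label{sec2}

\subsection{Laplacians on the spherical simplex.}
For $d\ge1$ let
\[
\Sigma_d=\{x=(x_0,\dots,x_d)\in S^d\,|\ x_0,\dots,x_d\ge0\},\qquad F_i=\Sigma_d\cap\{x_i=0\},
\]
and put $\kappa_d=(d-1)/2$. Let $\cV$ be a finite dimensional complex Hilbert space and let $\bP=(P_0,\dots,P_d)$ be orthogonal projections in $\cV$. They are not assumed to commute. We denote by $L_\bP$ the operator in $L^2(\Sigma_d;\cV)$ defined by the form $\int|\nabla u|^2$ on the domain
\begin{equation}\label{dom}
\{u\in H^1(\Sigma_d;\cV)\,|\ (I-P_i)u=0\text{ on }F_i,\ 0\le i\le d\}.
\end{equation}
It has compact resolvent. We set
\[
A_\bP=(L_\bP+\kappa_d^2)^{1/2}.
\]

If all $P_i$ are equal to one projection $P$, we write $L_P$ and $A_P$. The operator $L_P$ is the Neumann Laplacian on $\ran P$ and the Dirichlet Laplacian on $\ker P$. By reflection, its eigenfunctions are the spherical harmonics that are even, respectively odd, in every variable. A harmonic of degree $\ell$ has the eigenvalue $\ell(\ell+d-1)=(\ell+\kappa_d)^2-\kappa_d^2$. Hence
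\begin{equation}\label{lattice}
\spec(A_P)\subset\kappa_d+\N_0 .
\end{equation}

\begin{theorem}\label{abstract}
For each $d\ge1$ there is a constant $C_d$, depending only on $d$, with the following properties. Let $P,P_0,\dots,P_d$ be orthogonal projections in $\cV$ such that $\|P_i-P\|\le\tau$ for all $i$.

(i) One has $\|\cos(tA_\bP)-\cos(tA_P)\|\le C_d\tau$ for $|t|\le2\pi$.

(ii) Every eigenvalue of $A_\bP$ is within $C_d\tau$ of the set $\kappa_d+\N_0$.

(iii) If $C_d\tau<1/2$, then for each $j\in\kappa_d+\N_0$ the operators $A_\bP$ and $A_P$ have the same number of eigenvalues in $(j-1/2,j+1/2)$.
\end{theorem}

The proof is given at the end of this section, after four lemmas.

\subsection{Operators with clustered spectra.}
In this subsection $A$ and $B$ are nonnegative self-adjoint operators with compact resolvents in a Hilbert space $\cH$. We assume that $\spec(B)\subset\Lambda:=\kappa_*+\N_0$, where $2\kappa_*\in\N_0$, and that
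\begin{equation}\label{cos}
\|\cos(tA)-\cos(tB)\|\le\delta,\qquad 0\le t\le2\pi .
\end{equation}
For $j\in\Lambda$, let $\Pi_j$ be the orthogonal projection onto $\ker(B-j)$.

\begin{lemma}\label{near}
If $A\ge\kappa_*\ge1/2$, then every eigenvalue of $A$ is within $C\delta$ of $\Lambda$, where $C$ is an absolute constant.
\end{lemma}

\begin{proof}
Let $Av=\nu v$ and $\|v\|=1$. By \eqref{cos},
\[
\sum_{j\in\Lambda}\|\Pi_jv\|^2\int_0^{2\pi}(\cos\nu t-\cos jt)^2\,dt\le2\pi\delta^2 ,
\]
so one of the integrals is at most $2\pi\delta^2$. Fix the corresponding $j$. We may assume that $j\ne\nu$, and we put $p=(j+\nu)/2\ge1/2$ and $q=|j-\nu|/2$. Then $|\cos\nu t-\cos jt|=2|\sin pt\,\sin qt|$.

For any $s>0$, the set of $t\in[0,2\pi]$ with $|\sin st|\le\frac18\min(s,1)$ has measure at most $\pi/2$. Applying this to $s=p$ and $s=q$, we see that the integrand is at least $c\min(q,1)^2$ on a set of measure at least $\pi$, with an absolute $c>0$. Therefore $\min(q,1)\le C\delta$. Since $\nu\ge\kappa_*$, we have $\dist(\nu,\Lambda)\le\min(2q,1/2)$, and the lemma follows.
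\end{proof}

Let $\cK$ be another Hilbert space and $W:[0,\infty)\to\cB(\cK)$ a bounded function. We denote by $W(A)$ the operator on $\cH\otimes\cK$ that acts as $I\otimes W(\nu)$ on $\ker(A-\nu)\otimes\cK$ for each eigenvalue $\nu$. The next lemma uses averaging in time to build an intertwining operator, a device known from the theory of automorphism groups, cf.\ \cite{BR76}.

\begin{lemma}\label{calc}
Assume that every eigenvalue of $A$ is within $\eta$ of $\Lambda$, and put $\delta'=\delta+2\pi\eta$.

(i) If $\|W(\nu)\|\le1$ and $\|W(\nu)-W(\mu)\|\le K|\nu-\mu|$ for all $\nu,\mu\ge0$, then
\[
\|W(A)-W(B)\|\le K\eta+4\delta' .
\]

(ii) If $2\delta'<1$, then $A$ has exactly $\dim\ran\Pi_j$ eigenvalues in $(j-1/2,j+1/2)$ for each $j\in\Lambda$.
\end{lemma}

\begin{proof}
Let $\widetilde A$ be obtained from $A$ by moving each eigenvalue to a nearest point of $\Lambda$, and let $\widetilde\Pi_j$ be its spectral projections. Then
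\[
\|\cos(t\widetilde A)-\cos(tB)\|\le\delta'\quad(0\le t\le2\pi),\qquad\|W(A)-W(\widetilde A)\|\le K\eta .
\]
Define, as strong integrals,
\[
Z=\frac1\pi\int_0^{2\pi}\cos(t\widetilde A)\cos(tB)\,dt,\qquad Z_0=\frac1\pi\int_0^{2\pi}\cos^2(tB)\,dt .
\]
For $j,k\in\Lambda$ the numbers $j\pm k$ are integers. So the functions $\cos jt$, $j\in\Lambda$, are orthogonal on $[0,2\pi]$, and $\widetilde\Pi_jZ\Pi_k=0$ for $j\ne k$. Also, $Z_0$ equals $1$ on $\ran\Pi_j$ for $j>0$, and $2$ on $\ker B$. Since $\|Z-Z_0\|\le2\delta'$, the operator $U=ZZ_0^{-1}$ satisfies
\[
\|U-I\|\le2\delta',\qquad\widetilde\Pi_jU=U\Pi_j\quad(j\in\Lambda).
\]
If $2\delta'<1$, then $U$ is invertible and $\eta<1/2$, which gives (ii). In all cases $W(\widetilde A)(U\otimes I)=(U\otimes I)W(B)$. Hence
\[
W(\widetilde A)-W(B)=W(\widetilde A)\big((I-U)\otimes I\big)+\big((U-I)\otimes I\big)W(B),
\]
and this operator has norm at most $4\delta'$. This proves (i).
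\end{proof}

\subsection{Suspension and localization.}
For $\nu\ge0$ let $p_j^\nu$, $j\in\N_0$, be the orthonormal polynomials for the weight $(1-x^2)^\nu$ on $[-1,1]$, with $p_j^\nu(1)>0$. The Gegenbauer functions
\begin{equation}\label{phi}
\phi_j^\nu(r)=(\sin r)^{\nu+1/2}p_j^\nu(\cos r)
\end{equation}
form an orthonormal basis of $L^2(0,\pi)$. They satisfy \cite[Section 4.7]{Sz}
\begin{equation}\label{ode}
-(\phi_j^\nu)''+\frac{\nu^2-1/4}{\sin^2r}\,\phi_j^\nu=(j+\nu+\tfrac12)^2\phi_j^\nu .
\end{equation}
Let $\Gamma_\nu:\ell^2(\N_0)\to L^2(0,\pi)$ be the unitary operator that maps the $j$-th basis vector to $\phi_j^\nu$, and put
\[
W_t(\nu)=\Gamma_\nu\,\diag\big(\cos t(j+\nu+\tfrac12)\big)_{j\in\N_0}\Gamma_\nu^* .
\]
We prove in Lemma \ref{gegen} that $\|\Gamma_\nu-\Gamma_\mu\|\le\frac\pi2|\nu-\mu|$. It follows that
\begin{equation}\label{Wlip}
\|W_t(\nu)\|\le1,\qquad\|W_t(\nu)-W_t(\mu)\|\le(\pi+|t|)\,|\nu-\mu| .
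\end{equation}

We now remove one face of the simplex. Let
\[
\widehat\Sigma=\{x\in S^d\,|\ x_0,\dots,x_{d-1}\ge0\},\qquad \bP'=(P_0,\dots,P_{d-1}).
\]
Define $\widehat L_{\bP'}$ on $\widehat\Sigma$ as in \eqref{dom}, with the condition $(I-P_i)u=0$ on $\{x_i=0\}$ for $0\le i\le d-1$, and let $\widehat A_{\bP'}=(\widehat L_{\bP'}+\kappa_d^2)^{1/2}$. For $d\ge2$ we write the points of $\widehat\Sigma$ as $x=(y\sin r,\cos r)$, with $y\in\Sigma_{d-1}$ and $0\le r\le\pi$. Multiplication by $(\sin r)^{\kappa_d}$ is then a unitary map
\begin{equation}\label{ident}
L^2(\widehat\Sigma;\cV)\to L^2(\Sigma_{d-1};\cV)\otimes L^2(0,\pi),
\end{equation}
and this map does not depend on the projections.

\begin{lemma}\label{susp}
Let $d\ge2$. Under the identification \eqref{ident},
\[
\cos(t\widehat A_{\bP'})=W_t(A_{\bP'}),
\]
where $A_{\bP'}$ is the operator on $\Sigma_{d-1}$.
\end{lemma}

\begin{proof}
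The metric on $\widehat\Sigma$ is $dr^2+\sin^2r\,g_{\Sigma_{d-1}}$. Let $Y$ run through an orthonormal basis of eigenfunctions, $A_{\bP'}Y=\nu Y$. The functions
\[
u_{Y,j}=(\sin r)^{-\kappa_d}\phi_j^\nu(r)Y(y)=(\sin r)^{\nu-\kappa_{d-1}}p_j^\nu(\cos r)Y(y)
\]
form an orthonormal basis of $L^2(\widehat\Sigma;\cV)$. They belong to the form domain, because either $\nu>\kappa_{d-1}$, or $\nu=\kappa_{d-1}$ and $Y$ is constant.

Conjugation by $(\sin r)^{\kappa_d}$ turns the expression $-\Delta+\kappa_d^2$ into
\[
-\partial_r^2+\frac{L_{\bP'}+\kappa_{d-1}^2-1/4}{\sin^2r}.
\]
So, by \eqref{ode}, the function $u_{Y,j}$ satisfies the weak equation $(\widehat L_{\bP'}+\kappa_d^2)u=(j+\nu+\frac12)^2u$ against all test functions that vanish near the poles $r=0,\pi$.

Such test functions are dense in the form domain. Indeed, $u$ is approximated by the bounded functions $u\min(1,M/|u|)$. A bounded function can be cut off near a pole, since a point has zero capacity in dimension $d\ge2$. Both operations multiply $u$ by a scalar, so they preserve the boundary conditions. Thus $\widehat A_{\bP'}u_{Y,j}=(j+\nu+\frac12)u_{Y,j}$, which is the assertion.
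\end{proof}

Removing the face $F_i$ in place of $F_d$, we obtain in the same way operators that we denote by $\widehat A^{\,i}_\bP$ and $\widehat A^{\,i}_P$.

\begin{lemma}\label{local}
Let $d\ge1$, and assume that
\begin{equation}\label{loc}
\|\cos(t\widehat A^{\,i}_\bP)-\cos(t\widehat A^{\,i}_P)\|\le\delta\quad\text{for } |t|\le1,\ 0\le i\le d .
\end{equation}
Then $\|\cos(tA_\bP)-\cos(tA_P)\|\le C\delta$ for $|t|\le2\pi$, where $C$ depends only on $d$.
\end{lemma}

\begin{proof}
All form domains in question are invariant under multiplication by scalar Lipschitz functions. The usual energy estimate therefore applies, and solutions of the corresponding wave equations propagate with speed at most one.

Let $c=(d+1)^{-1/2}$. The sets $\{x_i\ge c\}$ cover $\Sigma_d$. Suppose that $f$ is supported in the $i$-th of them and that $|t|\le c/2$. Then $\cos(tA_\bP)f$ and $\cos(t\widehat A^{\,i}_\bP)f$ are supported in $\{x_i\ge c/2\}$. The two forms coincide near this set, so the two solutions are equal. The same holds with $P$ in place of $\bP$. Splitting an arbitrary $f$ into $d+1$ such pieces, we obtain
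\[
\|\cos(tA_\bP)-\cos(tA_P)\|\le(d+1)\delta,\qquad|t|\le c/2 .
\]
Finally, fix an integer $N\ge4\pi/c$. We have $\cos(tA)=T_N(\cos(tA/N))$, where $T_N$ is the Chebyshev polynomial, and a polynomial is a Lipschitz function on the unit ball of $\cB(\cH)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{abstract}]
Assertion (iii) follows from (i), (ii), \eqref{lattice} and Lemma \ref{calc}\,(ii), after enlarging $C_d$. We prove (i) and (ii) by induction on $d$.

Let $d=1$. Then $\widehat\Sigma$ is an interval of length $\pi$, with the same projection $P_0$ at both ends. Hence
\[
\cos(t\widehat A^{\,1}_\bP)=\cos(tA_{N})\otimes P_0+\cos(tA_{D})\otimes(I-P_0),
\]
where $A_N^2$ and $A_D^2$ are the scalar Neumann and Dirichlet Laplacians. A similar formula holds for $\widehat A^{\,0}_\bP$. So \eqref{loc} holds with $\delta=2\tau$, and Lemma \ref{local} gives (i).

To prove (ii), identify $\Sigma_1$ with $[0,\pi/2]$, so that $F_0=\{0\}$, and let $u$ be an eigenfunction of $A_\bP$ with eigenvalue $\nu>0$. Put $z_\pm=u\pm iu'/\nu$ and $S_k=2P_k-I$. At the end $F_k$ we have $(I-P_k)u=0$ and $P_ku'=0$, that is, $S_kz_+=z_-$. Moreover, $z_\pm(s)=e^{\mp i\nu s}z_\pm(0)$. It follows that $z_+(0)\ne0$ and
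\[
S_0S_1z_+(0)=e^{i\pi\nu}z_+(0).
\]
Thus $|e^{i\pi\nu}-1|\le\|S_0-S_1\|\le4\tau$, and $\dist(\nu,\N_0)\le2\tau$.

Now let $d\ge2$, and assume (i) and (ii) in dimension $d-1$. We apply Lemma \ref{calc}\,(i) on $\Sigma_{d-1}$, with $A=A_{\bP'}$, $B=A_P$, $\delta=\eta=C_{d-1}\tau$ and $W=W_t$. By \eqref{Wlip} and Lemma \ref{susp},
\[
\|\cos(t\widehat A^{\,d}_\bP)-\cos(t\widehat A^{\,d}_P)\|\le(5+9\pi)C_{d-1}\tau,\qquad|t|\le1 .
\]
The same bound holds for every other face, by permuting the coordinates. Lemma \ref{local} now gives (i) in dimension $d$. Since $A_\bP\ge\kappa_d\ge1/2$, Lemma \ref{near} gives (ii).
\end{proof}

\section{Applications}\label{sec3}

\subsection{A two-phase medium with $\theta$-periodic boundary conditions.}
Let $n\ge2$. Consider the tiling of $\R^n$ by the lattice translates of $Q$, and take its barycentric subdivision. We call the resulting $n$-simplices \emph{chambers}. There are $2^nn!$ of them in $Q$. The vertices of a chamber $c$ are $p_0,\dots,p_n$, where $p_i$ is the center of an $i$-dimensional face of the tiling. We denote by $s_ic$ the other chamber that contains the facet of $c$ opposite to $p_i$.

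Call $c$ \emph{white} if $\det(p_1-p_0,\dots,p_n-p_0)>0$, and \emph{black} otherwise. The coloring is periodic, and $c$ and $s_ic$ have different colors. In particular, one half of the chambers in $Q$ are white.

Let $b(x)=(b_0(x),\dots,b_n(x))$ be the barycentric coordinates of $x\in c$ with respect to $p_0,\dots,p_n$, and put
\[
\Phi(x)=b(x)/|b(x)|\in\Sigma_n .
\]
The map $\Phi:\R^n\to\Sigma_n$ is continuous and periodic. Its restriction $\Phi_c$ to a chamber is a diffeomorphism onto $\Sigma_n$, analytic up to the boundary, which takes the facet opposite to $p_i$ onto $F_i$. Let $g=(D\Phi)^\top D\Phi$ be the pull-back of the round metric. For $0<\tau<1$ define
\begin{equation}\label{medium}
\zeta=\begin{cases}1&\text{on white chambers},\\ \tau^2&\text{on black chambers},\end{cases}
\qquad\rho=\zeta\sqrt{\det g},\qquad\sigma=\rho\,g^{-1}.
\end{equation}
These coefficients are periodic and piecewise analytic. They are bounded, and so are their inverses.

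\begin{theorem}\label{twophase}
Let $n\ge2$, $0<\eps<1/2$ and $0<\tau\le\min(1/2,\eps/C_n)$, with $C_n$ from Theorem \ref{abstract}. Then the operator \eqref{H} with the coefficients \eqref{medium} satisfies \eqref{main} for all $\ell\in\N_0$, $\lambda\in G_\ell(\eps)$ and $\theta\in[0,1)^n$.
\end{theorem}

\begin{proof}
Fix $\theta$. Let $\cV$ be the space of functions $v$ on the set of chambers such that $v(c+a_j)=e^{2\pi i\theta_j}v(c)$, with the norm $\|v\|^2=\sum_{c\subset Q}|v(c)|^2$. To a $\theta$-periodic function $u$ on $\R^n$ we assign the function $v:\Sigma_n\to\cV$ given by
\[
v(x)(c)=\sqrt{\zeta_c}\;u(\Phi_c^{-1}(x)),
\]
where $\zeta_c$ is the value of $\zeta$ on $c$. This is a unitary map from $L^2(Q,\rho\,dx)$ onto $L^2(\Sigma_n;\cV)$. By \eqref{medium}, it takes $\int_Q(\sigma\nabla u,\nabla u)\,dx$ to $\int_{\Sigma_n}|\nabla v|^2$.

The function $u$ is in $H^1_{\rm loc}(\R^n)$ if and only if it is in $H^1$ on each chamber and its traces agree on common facets. This means that $v\in H^1(\Sigma_n;\cV)$ and that the trace of $v$ on $F_i$ takes values in
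\[
E_i=\{v\in\cV\,|\ v(s_ic)=\tau v(c)\text{ for all white }c\}.
\]
Hence $H_\theta$ is unitarily equivalent to $L_\bP$, where $P_i$ is the orthogonal projection onto $E_i$.

Let $P$ be the projection onto the functions supported on white chambers. The involution $s_i$ commutes with lattice translations and exchanges the colors. So $E_i$ is the graph of $\tau T_i$, where $T_i:\ran P\to\ker P$ is unitary. Therefore
\[
\|P_i-P\|=\tau(1+\tau^2)^{-1/2}\le\tau ,
\]
and Theorem \ref{abstract} applies with $d=n$ and $\kappa_d=\kappa$. By part (ii), $H_\theta$ has no eigenvalues in $G_\ell(\eps)$. By part (iii), for $\lambda\in G_\ell(\eps)$ the index $\mo(H_\theta-\lambda)$ is the number of eigenvalues of $A_P$ not exceeding $\ell+\kappa$.

It remains to count these. Both $\ran P$ and $\ker P$ have dimension $2^{n-1}n!$. The spherical harmonics of degree at most $\ell$ that are even in every variable span the restrictions to $S^n$ of the forms of degree $\lfloor\ell/2\rfloor$ in $x_0^2,\dots,x_n^2$. This space has dimension $\binom{\lfloor\ell/2\rfloor+n}{n}$. The harmonics of degree at most $\ell$ that are odd in every variable span $x_0\cdots x_n$ times the same space with $\ell-n-1$ in place of $\ell$, and there are none if $\ell\le n$. The total is $N_\ell$.
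\end{proof}

Since $N_{\ell+2}>N_\ell$, the intervals $G_\ell(\eps)$ lie in infinitely many distinct gaps. Their union has density $1-2\eps$ in $[0,\infty)$.

\subsection{Operators in divergence form.}
We now remove the weight $\rho$ by a triangular change of variables of Knothe's type \cite{Kn57}.

\begin{theorem}\label{divform}
For every $n\ge2$, every lattice in $\R^n$ and every $\eps\in(0,1/2)$ there is a periodic, uniformly elliptic, piecewise analytic, real symmetric matrix function $\widetilde\sigma$ such that $H=-\dv\widetilde\sigma\nabla$ satisfies \eqref{main} for all $\ell\in\N_0$, $\lambda\in G_\ell(\eps)$ and $\theta\in[0,1)^n$.
\end{theorem}

\begin{proof}
Start with the medium of Theorem \ref{twophase}. In the coordinates $\xi$ dual to $a_1,\dots,a_n$, the facets of the chambers lie in the hyperplanes $2\xi_i\in\Z$ and $\xi_i\pm\xi_j\in\Z$, $i\ne j$. The vector $a_1+2a_2+\dots+na_n$ is transversal to all of them, and it is the last vector of some basis of the lattice. Let $x_1,\dots,x_n$ be the coordinates in this basis. Put $\rho_n=\rho$ and, for $j=n,\dots,1$,
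\begin{align*}
\rho_{j-1}(x_1,\dots,x_{j-1})&=\int_0^1\rho_j(x_1,\dots,x_{j-1},s)\,ds,\\
\Psi_j(x)&=\frac1{\rho_{j-1}(x_1,\dots,x_{j-1})}\int_0^{x_j}\rho_j(x_1,\dots,x_{j-1},s)\,ds .
\end{align*}
By transversality, a line parallel to the last axis meets the hyperplanes above at points that depend affinely on $x_1,\dots,x_{n-1}$. So $\int_0^{x_n}\rho\,ds$ is continuous, and it is analytic up to the boundary on each piece of a periodic polyhedral partition. The further integrations preserve these two properties. Hence all $\Psi_j$ have them.

The map $\Psi=(\Psi_1,\dots,\Psi_n)$ commutes with lattice translations. Its differential is triangular, with the diagonal entries $\rho_j/\rho_{j-1}$. Thus $\Psi$ is a bi-Lipschitz homeomorphism of $\R^n$, and $\det D\Psi=\rho/\rho_0$, where $\rho_0$ is a constant. The map $u\mapsto\sqrt{\rho_0}\,u\circ\Psi^{-1}$ is unitary from $L^2(\rho\,dx)$ onto $L^2(dx)$, and it preserves $\theta$-periodicity. It transforms the operator of Theorem \ref{twophase} into $-\dv\widetilde\sigma\nabla$, where
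\[
\widetilde\sigma=\big(\rho^{-1}D\Psi\,\sigma\,(D\Psi)^\top\big)\circ\Psi^{-1}.\qedhere
\]
\end{proof}

\subsection{Matrix valued potentials and planar photonic crystals.}
Following \cite{LSS}, we call $t$ a conjugate point of a family of self-adjoint operators $T_t$ if $\ker T_t\ne\{0\}$. The next corollary shows that, in the gaps, no uniformly bounded family of potentials has conjugate points, whatever the quasi-momentum. We let $H$ act componentwise on $\C^m$-valued functions.

\begin{corollary}\label{pot}
Let $H$ be as in Theorem \ref{twophase} or Theorem \ref{divform}. Let $V$ be a measurable Hermitian $m\times m$ matrix function with $\|V\|_{L^\infty}\le M$, and assume that $[\lambda-M,\lambda+M]\subset G_\ell(\eps)$. Then $\lambda\notin\spec(H+V)$. If $V$ is periodic, then for all $\theta$
\[
\ker(H_\theta+V-\lambda)=\{0\},\qquad\mo(H_\theta+V-\lambda)=mN_\ell .
\]
\end{corollary}

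\begin{proof}
The distance from $\lambda$ to $\spec(H)$ exceeds $M$. So $H+sV-\lambda$ is invertible for $0\le s\le1$, and so is $H_\theta+sV-\lambda$ in the periodic case. The Morse index is therefore constant in $s$.
\end{proof}

Let now $n=2$. With $g$ and $\zeta$ as in \eqref{medium}, consider the medium in $\R^3$, independent of the third coordinate, whose permittivity and permeability tensors are
\[
\boldsymbol\epsilon=\zeta\sqrt{\det g}\,\diag(g^{-1},1),\qquad\boldsymbol\mu=\zeta^{-1}\sqrt{\det g}\,\diag(g^{-1},1).
\]

\begin{corollary}\label{max}
Let $\tau$ be as in Theorem \ref{twophase}. If $\omega^2\in G_\ell(\eps)$ for some $\ell$, then Maxwell's equations in this medium have no Bloch waves of frequency $\omega$ that are independent of the third coordinate, in either polarization.
\end{corollary}

\begin{proof}
The matrix $M=\sqrt{\det g}\,g^{-1}$ is symmetric and has determinant one. So $J^\top M^{-1}J=M$, where $J$ is the rotation by $\pi/2$. Consequently, the third component of the electric field solves $Hu=\omega^2u$ with the coefficients \eqref{medium}. The third component of the magnetic field solves the same equation with $\zeta^{-1}$ in place of $\zeta$. Up to a constant factor, this only exchanges the colors. Both components vanish by Theorem \ref{twophase}, and they determine the field.
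\end{proof}

\section{The size of the gaps for smooth coefficients}\label{sec4}

The last result shows that the gaps in \eqref{main} have the largest possible order, and that some singularity of the coefficients is needed to reach it. The argument is a standard use of Gaussian beams. Part (ii) is in the spirit of Helton's theorem \cite{H77}, by which clustering of the spectrum on a smooth compact manifold forces the geodesics to be closed.

\begin{theorem}\label{smooth}
Let $H$ be a periodic operator \eqref{H}.

(i) If $\sigma$ and $\rho$ are smooth on some nonempty open set, then $\dist(\lambda,\spec(H))=O(\sqrt\lambda)$ as $\lambda\to\infty$.

(ii) If $\sigma$ and $\rho$ are smooth on $\R^n$, then $\dist(\lambda,\spec(H))=o(\sqrt\lambda)$ as $\lambda\to\infty$.
\end{theorem}

\begin{proof}
Let $\gamma:[0,T]\to\R^n$ be an embedded unit speed geodesic of the metric $\rho\sigma^{-1}$, lying in the set where the coefficients are smooth. In a thin tube around $\gamma$ there is a Gaussian beam $u_\omega=\omega^{(n-1)/4}ae^{i\omega\varphi}$, see \cite{R82}. It has the following properties: $\nabla\varphi=\dot\gamma$ on $\gamma$; $\|(H-\omega^2)u_\omega\|=O(\omega^{1/2})$ in the tube; and $|u_\omega|^2\rho\,dx$ converges weakly to the arc length $ds$ on $\gamma$.

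Fix a nonzero $\chi\in C_0^\infty(0,1)$, extend $s$ smoothly to the tube, and take $\chi(s/T)u_\omega$ as a trial function. The leading term of the commutator is $-2i\omega T^{-1}\chi'(s/T)u_\omega$. Hence
\[
\limsup_{\omega\to\infty}\ \omega^{-1}\dist(\omega^2,\spec(H))\le\frac2T\,\frac{\|\chi'\|_{L^2}}{\|\chi\|_{L^2}} .
\]
This proves (i). In case (ii) the metric is smooth and complete on $\R^n$, so it has minimizing geodesic segments of every length $T$, and we let $T\to\infty$.
\end{proof}

\appendix
\section{The Gegenbauer basis as a function of the order}

Boundedness of the passage from one Gegenbauer basis to another, in weighted $L^p$ spaces, is the transplantation theorem of Askey and Wainger \cite{AW66}. The dependence of the Hankel transform on its order, in operator norm, is studied in \cite{BDG11}. We need the following uniform $L^2$ estimate, for which we give a direct proof.

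\begin{lemma}\label{gegen}
For all $\nu,\mu\ge0$ one has $\|\Gamma_\nu-\Gamma_\mu\|\le\frac\pi2|\nu-\mu|$.
\end{lemma}

\begin{proof}
Each function \eqref{phi} is continuous in $\nu\ge0$ and continuously differentiable in $\nu>0$, with values in $L^2(0,\pi)$. It therefore suffices to show that, for $\nu>0$, the matrix
\[
K_{jk}=(\partial_\nu\phi_k,\phi_j)_{L^2(0,\pi)}
\]
has norm at most $\pi/2$ in $\ell^2(\N_0)$. Here and below we omit the superscript $\nu$. The matrix $K$ is antisymmetric, because the basis is real and orthonormal. By the symmetry $r\mapsto\pi-r$, we have $K_{jk}=0$ unless $j-k$ is even.

Put $e_j=j+\nu+1/2$ and
\[
M_{jk}=\int_0^\pi\frac{\phi_j\phi_k}{\sin^2r}\,dr=\int_{-1}^1p_jp_k(1-x^2)^{\nu-1}\,dx .
\]
Differentiate \eqref{ode} for $\phi_k$ with respect to $\nu$, multiply by $\phi_j$, and integrate by parts. The boundary terms at distance $r$ from the ends are $O(r^{2\nu}|\log r|)$ and vanish in the limit. We obtain
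\begin{equation}\label{KM}
(e_j^2-e_k^2)K_{jk}=2e_k\delta_{jk}-2\nu M_{jk}.
\end{equation}
In particular, $M_{jj}=e_j/\nu$.

Let $k\le j$ have the same parity as $j$, and let $\iota\in\{0,1\}$ be this parity. Then $p_k-p_k(1)x^\iota=(1-x^2)q$, where $q$ is zero or a polynomial of degree less than $j$. By orthogonality,
\[
M_{jk}=p_k(1)\int_{-1}^1x^\iota p_j(1-x^2)^{\nu-1}\,dx=\frac{p_k(1)}{p_j(1)}\,M_{jj}=\frac{\sqrt{e_je_k}}{\nu}\,\frac{\alpha_k}{\alpha_j},
\]
where $\alpha_j=p_j(1)e_j^{-1/2}$. The inequality $M_{jk}^2\le M_{jj}M_{kk}$ shows that $\alpha_k\le\alpha_j$. Thus \eqref{KM} gives, for all $j\ne k$ of the same parity,
\[
K_{jk}=-\frac1{j-k}\cdot\operatorname{sech}\frac{\log e_j-\log e_k}2\cdot\exp\big(-|\log\alpha_j-\log\alpha_k|\big).
\]

By Hilbert's inequality, the matrix with entries $1/(j-k)$ off the diagonal and zeros on it, restricted to one parity class, has norm at most $\pi/2$. The functions $\operatorname{sech}(s/2)$ and $e^{-|s|}$ are Fourier transforms of probability measures. So multiplying a matrix entrywise by either of the last two factors amounts to averaging its conjugates by diagonal unitary matrices, and this does not increase the norm. Hence $\|K\|\le\pi/2$.
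\end{proof}

\end{document}
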